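\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\q}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\bc}{\bar\chi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Monotonicity of the normalized counting function\\ and a universal form of P\'olya's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

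\begin{abstract}
We prove that in every sufficiently large dimension $d$ the Dirichlet eigenvalues of an arbitrary open set of finite measure satisfy $\lambda_j/\lambda_k\le (j/k)^{2/d}$ as soon as $j/k$ exceeds a constant depending only on $d$. In other words, the monotonicity of normalized Riesz means, known from commutator identities for orders $\rho\ge2$, persists down to the counting function itself when the two energies are a fixed ratio apart. The inequality is universal and Weyl-sharp, and its limit $j\to\infty$ is P\'olya's conjecture in these dimensions.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ be open and of finite measure, with Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$, counting function $N(\lambda)=\#\{j:\lambda_j<\lambda\}$ and Riesz means $R_\rho(\lambda)=\sum_j(\lambda-\lambda_j)_+^\rho$. Universal bounds constrain these quantities in terms of the dimension alone \cite{As}. Semiclassical bounds compare them with the Weyl term $L_d|\Omega|\lambda^{d/2}$, where $L_d=(2\pi)^{-d}|B_1|$. The two subjects are linked in \cite{HaSt,HaHe,HaSt2}: the trace identities behind Yang's inequality imply that $R_\rho(\lambda)/\lambda^{\rho+d/2}$ is nondecreasing for $\rho\ge2$, so for these $\rho$ the semiclassical bound is the limit of a universal one. They also bound ratios of eigenvalues, or of their means, by $(j/k)^{2/d}$ times a constant larger than one \cite{ChYa,HaHe,HaSt2}.

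For smaller $\rho$ much less is known. The semiclassical bound for $\rho=1$ is the Berezin--Li--Yau inequality \cite{Be,LiYa}; see \cite{We,FLP} for remainders and \cite{Sp} for a planar proof by a trace identity. For $\rho=0$ it is P\'olya's conjecture, known for tiling domains \cite{Po}, balls \cite{FLPS}, simply connected planar domains \cite{TaWa} and some other special classes. The function $N(\lambda)/\lambda^{d/2}$ cannot be monotone, since it decreases between eigenvalues. We show that in high dimensions it is monotone at any fixed, sufficiently large, ratio of energies.

\begin{theorem}\label{main}
There is $d_0$ such that for every $d\ge d_0$ there is $C_d$ with the following property. For every open $\Omega\subset\R^d$ of finite measure,
\[
\frac{N(\lambda)}{\lambda^{d/2}}\le\frac{N(\mu)}{\mu^{d/2}}\qquad\text{whenever }\mu\ge C_d\lambda>0 .
\]
\end{theorem}

\begin{corollary}
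For $d\ge d_0$,
\begin{equation}\label{ratio}
\frac{\lambda_j}{\lambda_k}\le\Big(\frac jk\Big)^{2/d}\qquad\text{whenever } j\ge C_d^{d/2}k .
\end{equation}
Moreover $R_\rho(\lambda)/\lambda^{\rho+d/2}\le R_\rho(\mu)/\mu^{\rho+d/2}$ for all $\rho>0$ and $\mu\ge C_d\lambda$, and P\'olya's inequality $N(\lambda)\le L_d|\Omega|\lambda^{d/2}$ holds for all $\lambda$.
\end{corollary}

\begin{proof}
For \eqref{ratio} take $\lambda\downarrow\lambda_k$ and $\mu=(j/k)^{2/d}\lambda$. The second statement follows by integration, and the third from Weyl's law as $\mu\to\infty$.
\end{proof}

By Weyl's law the constant one in \eqref{ratio} cannot be lowered for any $\Omega$. We do not compute $d_0$ or $C_d$, and the method does not reach low dimensions.

Section~\ref{sec:abs} treats one coordinate as a time and counts eigenvalues by a matrix Pr\"ufer phase \cite{At,SU}. The use of operator-valued coefficients follows Laptev and Weidl \cite{LW}. Section~\ref{sec:tr} contains a trace identity in the spirit of \cite{HaSt}, and Section~\ref{sec:up} deduces P\'olya's inequality with a negative boundary term. The dimension enters because a set changes slowly in a typical direction. That inequality does not suffice for Theorem~\ref{main}: obstacles of negligible volume still lower $N(\mu)$, so we must show that they lower $N(\lambda)$, at every $\lambda$, by a fixed multiple of their capacity. This is done in Section~\ref{sec:cap}, and Section~\ref{sec:app} completes the proof.

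The boundary term is measured as follows. Fourier transforms are unitary.

\begin{definition}
The \emph{heat perimeter} of an integrable function $0\le\vr\le1$ is
\[
P(\vr)=\int\vr\,(1-e^{\Delta}\vr)=\int\vr(1-\vr)+\int|\hat\vr(q)|^2(1-e^{-|q|^2})\,dq .
\]
\end{definition}

\begin{proposition}\label{per}
$|P(\vr)-P(\tilde\vr)|\le\|\vr-\tilde\vr\|_{L^1}$, and $\int|\hat\vr|^2\min(1,|q|)^{11/10}\le CP(\vr)$ with $C$ independent of the dimension.
\end{proposition}

\begin{proof}
The first claim holds because $|1-2e^\Delta\vr|\le1$. For $k\in\mathbb N$ we have $\|\vr-\vr(\cdot+kh)\|_{L^2}^2\le k\|\vr-\vr(\cdot+h)\|_{L^1}$. Use $|a-b|\le a(1-b)+b(1-a)$ and average $h$ against the heat kernel. This gives $\int|\hat\vr|^2(1-e^{-k^2|q|^2})\le kP(\vr)$. Now sum over $k=2^j$ with weights $k^{-11/10}$.
\end{proof}

\section{Abstract counting inequalities}\label{sec:abs}

The \emph{index} of a quadratic form is the largest dimension of a subspace on which it is negative.

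\begin{lemma}\label{phase}
Let $Y,Z$ be integrable Hermitian $k\times k$ matrix functions on $(0,t_1)$, with $Y\ge\mathrm{const}>0$. Let $U$ be the unitary solution of
\begin{equation}\label{ric}
U'=i(YU+UY)+\tfrac i2(U-1)Z(U-1),\qquad U(0)=1,
\end{equation}
and put $\Theta=\int\tr\big(Y-\frac14(U-1)^*Z(U-1)\big)dt$. The index of $\int\av{a',Y^{-1}a'}-\av{a,(Y-Z)a}$ with Dirichlet conditions is at most $\Theta/\pi$. For continuous $Y,Z$ it is at least $\Theta/\pi-k$.
\end{lemma}

\begin{proof}
Let the matrices $a,b$ solve $a'=Yb$, $b'=(Z-Y)a$, $a(0)=0$, $b(0)=1$. Then $U=(b+ia)(b-ia)^{-1}$, and $\arg\det U$ increases by $2\Theta$. For continuous coefficients the Morse index theorem (see \cite{At,SU}) identifies the index with the number of interior points, with multiplicity, at which $U$ has the eigenvalue $1$. On $\ker(U-1)$ the form $-iU^*U'$ equals $2Y>0$, so the eigenphases cross $2\pi\mathbb Z$ only upwards. Both bounds follow. The upper bound extends to integrable coefficients by approximation, since the index is lower semicontinuous.
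\end{proof}

\begin{proposition}\label{count}
Let $a,z,e$ be Hilbert space valued functions of $t\in\R$ depending linearly on an element $u$ of a finite-dimensional space $\mathcal V$. Suppose that $a$ has compact support and $a'=C(t)^*z$. Let $\eta,\sigma$ be commuting injective nonnegative operators independent of $t$. If
\[
\int|z|^2+|\eta^{1/2}e'|^2+|\sigma^{1/2}e|^2<\int|Ca|^2+|L_1a|^2+|L_2e|^2\qquad\text{for all }u\ne0,
\]
then $\pi\dim\mathcal V\le\int\big(\|C\|_{HS}^2+\|L_1\|_{HS}^2+2\|L_2(\eta\sigma)^{-1/4}\|_{HS}^2\big)dt$.
\end{proposition}

\begin{proof}
By the Birman--Schwinger principle, the terms in $e$ form a quadratic form of index at most $\frac12\int\|L_2(\eta\sigma)^{-1/4}\|^2_{HS}$. On a subspace of at most this codimension we therefore have $\int|z|^2<\int\av{a,Ya}$, where $Y=C^*C+L_1^*L_1$. This persists when $a$ is replaced by $\Pi a$ for a suitable finite-rank projection $\Pi$. Since $\av{\Pi a',(\Pi Y\Pi+\delta)^{-1}\Pi a'}\le|z|^2$, we may apply Lemma~\ref{phase} with $Z=0$ and let $\delta\to0$.
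\end{proof}

We say that $|L_1a|^2$ and $|L_2e|^2$ are \emph{absorbed}, and call their contribution to the bound their \emph{cost}.

\section{Trace inequalities for Toeplitz operators}\label{sec:tr}

In this section and the next, implied constants depend only on the indicated parameters, never on $d$, and $d$ is taken large after all parameters are fixed.

Write $d=n+1$ and $x=(t,y)$, with dual variable $q=(q_t,q_y)$. By scaling we take $\lambda=n/2$. On $L^2(\R^n)$ put
\[
p=-i\nabla_y,\qquad E=\tfrac n2-|p|^2,\qquad\kappa=E_+^{1/2},\qquad\Upsilon=1+|E|^{-5/6},\qquad \Pi_-=1(E<0).
\]
Negative powers of $\kappa$ are zero on the range of $\Pi_-$. The form of $-\Delta-\lambda$ is $\q(u)=\int(|u'|^2-\av{u,Eu})\,dt$.

The image of $(2\pi)^{-n}dp$ under $E$ is $\nu_0(1-2e/n)_+^{n/2-1}de\le3\nu_0\exp(-e)\,de$ for a constant $\nu_0$. We normalize by
\[
\av F=\nu_0^{-1}(2\pi)^{-n}\int F\,dp,\qquad \Tr=\nu_0^{-1}\int dt\,\tr ,
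\]
and let $\|\cdot\|_1,\|\cdot\|_2$ be the Schatten norms for $\Tr$. Costs are also divided by $\nu_0$. Then $L_d\lambda^{d/2}=\nu_0\av\kappa/\pi$, and $\av\kappa\to\sqrt\pi/2$. We shall often use that
\begin{equation}\label{kick}
E(p+q)=E(p)-2p\cdot q-|q|^2,
\end{equation}
where $(p\cdot q)^2$ has mean at most $|q|^2$ on each level set of $E$ above $-n/2$. For $\vr$ on $\R^d$ put $P_\perp(\vr)=\int P(\vr(t,\cdot))\,dt$. Then $P_\perp(\vr)\le P(\vr)\le P_\perp(\vr)+\|\partial_t\vr\|_{L^2}^2$.

\begin{lemma}\label{comm}
Let $F(E)$ vanish for $E\le-A$, and let $F,F',F_1,F_2$ be bounded by a power of $1+E_+$. Then
\begin{equation}\label{c1}
\|F_1[\vr,F]F_2\|_2^2+\|(1-\vr)^{1/2}F\vr^{1/2}\|_2^2\lesssim P_\perp(\vr),
\end{equation}
and the same holds for the vector symbol $Fp/\sqrt d$. Moreover,
\begin{equation}\label{c2}
\|[\kappa,\vr]\Upsilon^{1/2}\|_2^2+\|\min(1,E_-)^{1/3}\vr\,\kappa^{1/2}\|_2^2\lesssim P_\perp(\vr).
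\end{equation}
If $h$ is supported in $[0,\eps]$, $\eps\le1$, and $|h(e)-h(e')|\lesssim|\kappa(e)-\kappa(e')|$, then
\begin{equation}\label{c3}
\|F_1[h,\vr]F_2\Upsilon^{1/2}\|_2^2\lesssim\eps^{1/45}P_\perp(\vr).
\end{equation}
\end{lemma}

\begin{proof}
The second term of \eqref{c1} equals $\av{|F|^2}\int\vr(1-\vr)+\frac12\|[\vr,F]\|_2^2$. Each of the other terms has the form $\int|\hat\vr(q)|^2\av{\Phi(\cdot,\cdot+q_y)}\,dq$, where
\[
\Phi(p,p')\lesssim\min(1,|E-E'|+|p-p'|)^{11/10}\,\big(w(E)+w(E')\big)
\]
and $w(e)=(|e|^{-a}+(1+|e|)^k)1(e\ge-A-1)$ for some $a<1$ and $k$. For \eqref{c2} this follows from $|\kappa(e)-\kappa(e')|^2\lesssim|e-e'|^{9/8}|e|^{-1/8}$ and $e_-^{2/3}\kappa(e')\le|e-e'|^{7/6}$. For \eqref{c3}, interpolate the first of these bounds with $|h|^2\lesssim\eps$. By \eqref{kick}, $\av\Phi\lesssim\min(1,|q_y|)^{11/10}$, and Proposition~\ref{per} applies in each slice.
\end{proof}

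Put $DX=(d^{-1/2}[y_j,X])_{j\le n}$ and $\nn X_\eps=\|X\|_2+\eps\|DX\|_2$. Call a uniformly bounded family $A(t)$ \emph{local} if $DA$ is uniformly bounded both as a row and as a column. Multiplication by a local operator on either side is bounded for $\nn\cdot_1$. It is bounded for $\nn\cdot_\eps$ as soon as $DA=O(1/\eps)$. Bounded functions of $x$ are local, and $\nn{w(x)F(E)}_1\lesssim\|w\|_{L^2}$ for $F$ as in Lemma~\ref{comm}.

\begin{lemma}\label{loc}
For $0<\eps\le1$ we have $\|X\Upsilon^{1/2}\|_2^2\lesssim\eps^{-5/6}\nn X_\eps^2$.
\end{lemma}

\begin{proof}
For an interval $I\subset[-1,1]$ let $F(e)=|I\cap(-\infty,e)|$. Then $\frac i2\sum_j[y_j,p_jF(E)]=|p|^21_I(E)-\frac n2F(E)$. Take the trace against $X^*X$ and move the commutator onto $X^*X$. This gives $\|X1_I(E)\|_2^2\lesssim|I|\,\|X\|_2(\|X\|_2+\|DX\|_2)$. Use this on dyadic intervals in $|E|<\eps$, and use $\Upsilon\le2\eps^{-5/6}$ elsewhere.
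\end{proof}

We use the Helffer--Sj\"ostrand formula \cite{Da}. If $F$ is a symbol of order $a<0$, then $F(T)=\int(T-z)^{-1}d\varpi(z)$, where $\varpi$ has density $O(\av z^{a-1}(|\Im z|/\av z)^k)$ for any prescribed $k$.

Fix a smooth nondecreasing $b_1\ge0$ with $b_1(x)=0$ for $x\le-1$, $b_1(x)^2\ge x$, and equality for $x\ge1$. Let $b(x)=\sqrt{x_0}\,b_1(x/x_0)$, where $x_0\le1$ is chosen in Lemma~\ref{gain}. For $0\le\Lambda\le\Lambda_1$ and Lipschitz $\vr=\zeta^2$ put
\[
b=b(E+\Lambda),\quad f=b^2,\quad M=b\zeta,\quad S=MM^*=b\vr b\le f,\quad T=M^*M=\zeta f\zeta,\quad B=P_\perp(\vr).
\]
Since $Db$ and $Df$ are bounded, $F(T)$ and $MF(T)$ are local for $F\in C_c^\infty$. On $r,s>0$ define the positive measures
\[
m(dr,ds)=\Tr 1_{dr}(S)1_{ds}(f),\qquad k=r(s-r)^2m,\qquad k_1(dr)=\int_s r(s-r)\,m(dr,ds).
\]
The last is positive because $S\le f$. Note that $\int(r/s)G(s)\,dm=\av{G(f)}\int\vr$ when $G(0)=0$.

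\begin{lemma}\label{toep}
Let $\Xi=(f-S)S$ and $\Gamma=(f-S)M=fM-MT$. Then
\[
\|\Xi\|_1+\nn\Gamma_1^2+\int r|s-r|^{13/12}dm\lesssim_{x_0,\Lambda_1}B .
\]
In particular $k_1$ and $k$, whose masses are $\Tr\Xi$ and $\|\Gamma\|_2^2$, have mass $O(B)$.
\end{lemma}

\begin{proof}
We have $\Gamma=(1-\vr)bf\zeta-[b,\vr]f\zeta$, which is bounded by \eqref{c1}. The same manipulation bounds $D\Gamma$. Next,
\[
\Xi=b\vr(1-\vr)fb+(1-\vr)b[f,\vr]b-[b,\vr][f,\vr]b,
\]
and only $b[f,\vr]b$ needs attention. Let $g$ be a smooth step function of $\bar\vr=e^{\Delta_y}\vr$, rising from $0$ to $1$ on $[\frac13,\frac23]$. Then $\|\vr-g\|_{L^1}\lesssim B$. Also $\|\nabla_yg\|_{L^1}\lesssim B$, because $|\nabla_y\bar\vr|\le1$ and $\int\bar\vr(1-\bar\vr)\le2B$.

The first bound lets us replace $\vr$ by $g$. On the support of $b$, $f$ is the sum of $E+\Lambda$ and a $C_c^\infty$ function of $E$, so Duhamel's formula reduces us to $b[E,g]b=ib(p\cdot\nabla g+\nabla g\cdot p)b$. This is an integral over $y$ of operators of rank two, and by \eqref{kick} its trace norm is $\lesssim\|\nabla_yg\|_{L^1}$.

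Finally,
\[
\int|e^{i\xi s}-e^{i\xi r}|^2r\,dm=2\Re\Tr(1-e^{i\xi f}e^{-i\xi S})S\le2|\xi|\,\|\Xi\|_1 .
\]
Hence $\int_{|s-r|>\delta}r\,dm\lesssim B/\delta$. Sum over dyadic $\delta\le1$, and use the mass of $k$ for $|s-r|>1$.
\end{proof}

The next lemma says that in high dimensions a shift of the energy merely rescales these measures. Superscripts indicate the value of $\Lambda$.

\begin{lemma}\label{cov}
Let $I^\Lambda=\int F\,dk_1^\Lambda+\int\Psi\,dk^\Lambda$, where $(F,\Psi)$ ranges over a compact subset of $C_0([0,\infty))\times C_0([0,\infty)^2)$. For each $\delta>0$ there is $C$, independent of $d$ and $\vr$, such that
\[
|I^\Lambda-e^\Lambda I^0|\le\delta B+Cd^{-1/2}\big(B+\|\nabla\vr\|_{L^1}\big),\qquad0\le\Lambda\le\Lambda_1 .
\]
\end{lemma}

\begin{proof}
Let $F,G\in C_c^\infty(\R)$ with $F(0)=0$, and put $X=G(E+\Lambda)F(S)$. We use the identity $\frac n2\Tr X=\frac i2\sum_j\Tr p_j[y_j,X]$. Here
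\[
\tfrac i2[y_j,G]=p_jG',\qquad\tfrac i2[y_j,S]=p_jb'\vr b+b\vr b'p_j .
\]
Express $F(S)$ through $R=(S-z)^{-1}$, and commute each new factor $p_j$ through the adjacent resolvent so that it meets the other $p_j$. The main terms add up to $\partial_\Lambda\Tr|p|^2X$. Each error contains $[R,p_j]=-iRb(\partial_j\vr)bR$ and one factor $p_jG$. The remaining factors are $R$, $b'$, $\zeta$ and $M^*R$ or its adjoint, which are bounded. Cauchy--Schwarz in $j$ gives
\[
\tfrac n2\Tr X=\partial_\Lambda\Tr|p|^2X+O\big(\sqrt d\,\|\nabla\vr\|_{L^1}\big).
\]
The quantity $\av{GF(f)}\int\vr$ satisfies the same identity without error. The difference of the two is $A(\Lambda)=\Tr G\,(F_1(S)-F_1(f))S$, where $F_1(r)=F(r)/r$, and it is $O(\|\Xi\|_1)=O(B)$ for every such $G$. Since $|p|^2=\frac n2-E$, we obtain
\[
A(\Lambda)-A(0)=\int_0^\Lambda A+O\big(d^{-1/2}(B+\|\nabla\vr\|_{L^1})\big).
\]
By Gronwall's lemma, $A(\Lambda)=e^\Lambda A(0)$ up to such an error.

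This proves the claim for $\int\Phi\,dm$ whenever $\Phi$ is a finite sum of smooth compactly supported products $F(r)G(s)$ with $F(0)=0$, and $\Phi$ vanishes on the diagonal. The general case follows by uniform approximation, since $k$ and $k_1$ have mass $O(B)$, and truncating $\int F\,dk_1$ at $s=s_0$ costs $O(B/s_0)$ for compactly supported $F$.
\end{proof}

\begin{lemma}\label{gain}
There are absolute constants $c,x_0,\Lambda_1>0$ and a function $0\le\omega\in C_c^\infty(\R)$ supported in $[2x_0,\Lambda_1]$ such that
\[
\int\Big(G(r)-\frac rsG(s)\Big)dm^0\le-cB
\]
whenever $G(0)=0$ and $\|G''-(\omega*x_+^{1/2})''\|_\infty\le c$.
\end{lemma}

\begin{proof}
We quantify Berezin's argument \cite{Be}. The operator $T$ is the compression of $f\oplus0$ by the isometry $u\mapsto(\zeta u,(1-\vr)^{1/2}u)$. Thus $(r/s)m$, completed by mass on $s=0$, is a measure $\hat m$ under which $s$ has conditional mean $r$. Put $\hat k=(s-r)^2\hat m$; its first marginal is $k_1$. The integral in the lemma equals
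\[
-\int\!\!\int_0^1(1-\xi)\,G''(r+\xi(s-r))\,d\xi\,d\hat k .
\]
The integrals of $1$, $r^2$ and $s^2$ against $\hat k$ are
\[
\|(1-\vr)^{1/2}f\zeta\|_2^2,\qquad\|(1-\vr)^{1/2}f\vr f\zeta\|_2^2,\qquad\|f(1-\vr)f\zeta\|_2^2 .
\]
They are $O(B)$ by \eqref{c1} after at most one commutation, uniformly in $x_0$ because $f$ is uniformly Lipschitz.

Taking $G(r)=r^3$ and using $S\le f$, we find
\[
\int(2r+s)\,d\hat k\ge\Tr\vr f^3-\Tr fS^2=\av{f^3}\int\vr(1-\vr)+\frac12\int|\hat\vr|^2\av{(f-\tilde f)^2(f+\tilde f)}\gtrsim B,
\]
where $\tilde f(p)=f(p+q_y)$. For the last step restrict to $2\le E\le3$ and $p\cdot q_y\ge|q_y|/4$, where $f-\tilde f\ge\min(1,|q_y|/2)$. Hence, for an absolute $c_0>0$, $\hat k$ gives mass $\gtrsim B$ to $\{c_0\le r+s\le1/c_0\}$.

Let $x_0=c_0/32$. Let $\omega$ increase from $0$ to $1$ on $[c_0/16,c_0/8]$, equal $1$ up to $\Lambda_1/2$, and decrease to $0$ on $[\Lambda_1/2,\Lambda_1]$ with slope $O(1/\Lambda_1)$. In $(\omega*x_+^{1/2})''=\frac12\omega'*x_+^{-1/2}$ the increasing part contributes a nonnegative function, which is $\gtrsim1$ on $[c_0/4,1/c_0]$. The decreasing part contributes $O(\Lambda_1^{-1/2})$. Choose $\Lambda_1$ large and then $c$ small.
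\end{proof}

\section{Inequalities for the counting function}\label{sec:up}

\begin{theorem}\label{polya}
There are absolute $d_0,c,C>0$ such that the following holds for $d\ge d_0$. If $\Omega$ is open and of finite measure, $0\le W\le1$ and $\lambda=n/2$, then the index of $\q-W$ on $H_0^1(\Omega)$ is at most
\[
L_d\lambda^{d/2}\Big(|\Omega|-cP(1_\Omega)+C\int W\Big).
\]
\end{theorem}

Let $\mathcal V\subset C_c^\infty(\Omega)$ be a finite-dimensional space on which $\q-W$ is negative, and put $\mathcal N=\pi\dim\mathcal V/\nu_0$. Write $\chi=1_\Omega$, $\bc=1-\chi$ and $P=P(\chi)$. For $0<\vartheta,\tau\le\frac12$ let
\[
\theta=e^{\tau\Delta}\bc,\qquad w=\bc\,1(\theta<\vartheta),\qquad v=\int w .
\]
Thus $v$ is the volume of the dilute part of the complement. Both $\int\chi\theta=\int\bc(1-\theta)$ and $\int\theta(1-\theta)$ are at most $P$, so $v\le2P$. By averaging over rotations we choose the $t$-axis so that
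\begin{equation}\label{dir}
\int\big(|\hat\chi|^2\min(1,|q|^2)+|\hat w|^2\big)\frac{q_t^2}{|q|^2}\,dq\lesssim\frac Pd .
\end{equation}
The theorem follows from two lemmas.

\begin{lemma}\label{thick}
There is an absolute $c_1>0$ such that for every $\vartheta$, all sufficiently small $\tau$ and then all large $d$,
\[
\mathcal N\le\av\kappa|\Omega|-c_1P+2v+C_\vartheta\int W .
\]
\end{lemma}

\begin{lemma}\label{dilute}
There is an absolute $C_*$ such that for every $A\ge1$, all sufficiently small $\vartheta,\tau$ and all large $d$,
\[
\mathcal N\le\av\kappa|\Omega|+C_*P-Av+C_A\int W .
\]
\end{lemma}

Indeed, take $A=\max(1,4(C_*+1)/c_1)$. Use the first lemma if $v\le c_1P/4$, and the second otherwise.

\begin{proof}[Proof of Lemma~\ref{thick}]
Let $\zeta$ be a fixed smooth function of $\theta/\vartheta$ that decreases from $1$ to $0$ on $[\frac12,1]$, and let $\vr=\zeta^2$. Put $Z=\{\vartheta/2<\theta<\vartheta\}$ and $Z_1=\{\theta>\vartheta/2\}$. By the remarks above, \eqref{dir} and $|\nabla\theta|\le\tau^{-1/2}$,
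\[
|Z|+|\Omega\cap Z_1|+\|\vr-\chi\|_{L^1}+B\lesssim_\vartheta P,\qquad\|\nabla\vr\|_{L^1}+d\,\|\partial_t\zeta\|^2_{L^2}\lesssim_{\vartheta,\tau}P .
\]

\emph{Step 1: $u$ is small on $Z_1$.} For large $G$ put $g_1=\min(1,(E+G+1)_+)$, $g_2=\min(1,e^{\tau(E+G+1)})$ and $L_0=\theta g_1-g_2\bc g_1$. Since $\bc u=0$ for $u\in\mathcal V$, we have the first of the estimates
\begin{equation}\label{soft}
\tfrac\vartheta2|1_{Z_1}u|\le|\theta u|\le2|(1-g_1)u|+|L_0u|,\qquad\nn{L_0}_1^2\lesssim_G(\tau+1/d)P .
\end{equation}
For the second, note that $L_0$ has the Fourier kernel $\hat\chi(q)\big(g_2(p+q_y)-e^{-\tau|q|^2}\big)g_1(p)$. Replacing $|q|$ by $|q_y|$ costs $O_G(P/d)$, by \eqref{dir}. Use \eqref{kick} together with $|e^{-\tau\alpha}-e^{-\tau\beta}|\lesssim\min(\tau,\sqrt{\tau/\beta})\,|\alpha-\beta|$, for $\beta=|q_y|^2$. The remaining multiplier then has mean square $\lesssim_G\tau\min(1,|q|^2)$. So does $d^{-1/2}$ times its $p$-gradient: the gradient of $g_2(p+q_y)$ carries a factor $\tau g_2$ and vanishes unless $g_1(p)\le2|p\cdot q_y|+|q_y|^2$.

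For $0<\delta\le1$ we also have
\begin{equation}\label{pot}
\av{u,(f-T)u}=\Re\av{(1-\zeta)u,f(1+\zeta)u}\le\delta^{-1}|1_{Z_1}u|^2+\delta|1_{\Omega\cap Z_1}f(1+\zeta)u|^2,
\end{equation}
and $E\le f-\Lambda-(G-\Lambda_1)(1-g_1)^2$. Up to the errors in \eqref{pot}, we may therefore replace $E$ by $T-\Lambda$ and retain the positive term $(G-\Lambda_1)|(1-g_1)u|^2$.

\emph{Step 2: the variables for Proposition~\ref{count}.} Fix $\Lambda\in[2x_0,\Lambda_1]$ and $\eps\ll x_0$. Let $\phi_+^2+\phi^2+\phi_-^2=1$ be a smooth nonnegative partition at scale $\eps$, with $\phi$ supported in $|r-\Lambda|\le2\eps$ and $\phi_\pm$ in $\pm(r-\Lambda)\ge\eps$. With $J=MT^{-1/2}$, define an isometry $V$ and further operators by
\begin{gather*}
Vu=(u_1,u_2,u_3)=\big(J\phi_+(T)u,\ J\phi(T)u,\ \phi_-(T)u\big),\\
\mathcal K=(S-\Lambda)_+^{1/2}\oplus\kappa\oplus0,\qquad C_0=V^*\mathcal K^{1/2},\qquad a=C_0^*u .
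\end{gather*}
Put $\sigma=(\Lambda-f)_+\ge\min(E_-,x_0)$ and $\eta=\frac14\min(1,\sigma)^{2/3}$. Since $S-\Lambda\le f-\Lambda=\kappa^2-\sigma$,
\begin{equation}\label{leak}
\av{u,(T-\Lambda)u}\le|C_0a|^2+|(1-VV^*)\mathcal KVu|^2-|\sigma^{1/2}u_2|^2-\eps|u_3|^2 .
\end{equation}
Let $\mathcal R=0\oplus2\eta\oplus\frac12$, $z=(1-V^*\mathcal RV)^{1/2}u'$ and $C=(1-V^*\mathcal RV)^{-1/2}C_0$. Writing $V_j$ for the components of $V$,
\begin{gather*}
|u'|^2\ge|z|^2+|\eta^{1/2}u_2'|^2+\tfrac14|u_3'|^2-|V_2'u|^2-|V_3'u|^2,\qquad a'=C^*z+(C_0^*)'u,\\
|C_0a|\le|Ca|,\qquad\|C\|_2^2\le\|C_0\|_2^2+2\|\mathcal R^{1/2}VC_0\|_2^2 .
\end{gather*}
We take $e=(\Pi_-u_2,u_3)$. Since $u_2=\kappa^{-1/2}a_2+\Pi_-u_2$, a term $|Lu_2|^2$ is absorbed at cost $\lesssim\|L\Upsilon^{1/2}\|_2^2$. Also
\[
u=J^*u_2+\tfrac{\phi_+}{1+\phi}(T)J^*u_1+\tfrac{\phi_-}{1+\phi}(T)u_3,
\]
and $J^*$ acts on $u_2$ as a local operator. By Lemma~\ref{loc}, a term $|Lu|^2$ is therefore absorbed at cost $\lesssim_\eps\nn L_1^2$.

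\emph{Step 3: errors that can be made arbitrarily small.} The formula $T'=\zeta'f\zeta+\zeta f\zeta'$ gives $\nn{V_2'}_1^2+\nn{V_3'}_1^2\lesssim_\eps\|\zeta'\|_{L^2}^2$. The components of $C_0^*$ are $MF_1(T)$ and $\kappa^{1/2}MF_2(T)$, with symbols $F_j$ of negative order. Moreover,
\[
\big(M(T-z)^{-1}\big)'=(S-z)^{-1}b\zeta'\cdot1_Z\big(1-2\zeta f\zeta(T-z)^{-1}\big).
\]
We regard the Helffer--Sj\"ostrand integral as a product over a direct integral, and use $\kappa\le\sqrt d$. This writes $(C_0^*)'u=C_1^*z_1$ with
\[
\|C_1\|_2^2\lesssim_\eps\delta^{-1}\sqrt d\,\|\zeta'\|^2_{L^2},\qquad|z_1|^2\le\delta|1_Zu|^2+\delta|Lu|^2,\qquad\nn L_1^2\lesssim_\eps|Z| .
\]
We adjoin $z_1$ to $z$ and $C_1$ to $C$, and absorb $|z_1|^2$. Finally, $\av{u,Wu}\le2|W^{1/2}g_1u|^2+2|(1-g_1)u|^2$.

Choose $\delta$ small. Then choose $G$ so large that all multiples of $|(1-g_1)u|^2$ are covered by the term retained in Step~1. Then take $\tau$ small and $d$ large. By \eqref{soft}, for fixed $\eps$ and $\vartheta$ the errors of Steps~1 and~3 cost $o(1)P+C\int W$, where $o(1)$ is as small as we please.

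\emph{Step 4: errors at the threshold.} Let $\ell(r)=(\eps^2+(r-\Lambda)^2)^{1/2}$ and
\[
Q=B+\eps\int\frac{dk}{\ell(s)\ell(r)^2}+\eps\int\frac{dk_1}{\ell(r)^2}.
\]
Suppose $|F^{(j)}|\lesssim_j\ell^{1/2-j}$, and let $\gamma$ be a smooth cutoff at scale $\eps$ around $\Lambda$. We claim that
\begin{equation}\label{doi}
\nn{(F(f)-F(S))\gamma(S)}_\eps^2\lesssim\eps Q .
\end{equation}
By the definition of $Q$, the product rule and Lemma~\ref{toep}, the operator $X_0=\ell(f)^{-1/2}\,\Gamma\,\eps(T-\Lambda-i\eps)^{-1}$ satisfies $\nn{X_0}_\eps^2\lesssim\eps Q$. The function
\[
\ell(s)^{1/2}\,\frac{F(s)-F(r)}{s-r}\,\gamma(r)\,\frac{r-\Lambda-i\eps}\eps
\]
is bounded, and its derivatives of order $j$ are $O(\eps^{-j})$. Expand it in a Fourier integral in $r$. Then $(F(f)M-MF(T))\gamma(T)=\int A_\xi(f)X_0e^{i\xi T/\eps}d\xi$, with $|A_\xi|+\eps|A_\xi'|$ rapidly decreasing in $\xi$. To obtain \eqref{doi}, multiply on the right by the local operator $F_0(T)M^*$, where $F_0\in C_c^\infty$ equals $1/r$ near $[2x_0,\Lambda_1]$.

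Regard $\kappa$ as the function $\kappa(s)=(s-\Lambda)_+^{1/2}$ of $f$. Split it by a smooth cutoff as $\tilde\kappa+h$, with $h$ supported in $[\Lambda,\Lambda+\eps/2]$. Then \eqref{doi} applies to $F=\tilde\kappa$.

We have $\mathcal KVu-V\tilde\kappa(T)u=(0,y,0)$ with $y=(\kappa(f)-\tilde\kappa(S))u_2$. So the second term on the right of \eqref{leak} is at most $|\Pi y|^2$, where $\Pi=1(|S-\Lambda|>\eps)$. With $h_1=h(f)/f$,
\[
y=(\tilde\kappa(f)-\tilde\kappa(S))u_2+Sh_1u_2+b[h_1,\vr]b\,u_2+h_1\Gamma F_0(T)M^*u_2 .
\]
The first term costs $\lesssim\eps^{1/6}Q$, by \eqref{doi} and Lemma~\ref{loc}. After applying $\Pi$, the second is $\Pi Sh_1\kappa^{-1/2}a_2$. It costs $\int_{|r-\Lambda|>\eps}(r/s)^2h^2\kappa^{-1}dm\lesssim\eps^{1/2}Q$. The third costs $\lesssim\eps^{1/45}B$ by \eqref{c3}, and the fourth $\lesssim\eps B$ by Lemma~\ref{toep}.

Next,
\[
\|\mathcal R^{1/2}VC_0\|_2^2\lesssim\int\phi^2(r)\big(\eta(s)\phi_+^2(r)\kappa(r)+\phi_-^2(r)\kappa(s)\big)dm+\|\kappa^{1/2}\phi^2(S)\eta^{1/2}\|_2^2 .
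\]
The integral is $\lesssim\eps^{1/2}Q$, since $|s-r|\gtrsim\ell(s)$ on its support. For $F(s)=(s-\Lambda)\ell(s)^{-1/2}$ one has $\kappa(s)\eta(s')\lesssim|F(s)-F(s')|^2(1+\sigma(s')^{-5/6})$. The last term is therefore $\lesssim\|[F(f),\phi^2(S)]\Upsilon^{1/2}\|_2^2$. This is $\lesssim\eps^{1/6}Q$ by \eqref{doi}, its adjoint and Lemma~\ref{loc}.

Finally,
\[
\|C_0\|_2^2-\av\kappa\int\vr=I(\Lambda)+\int\phi^2(r)\big(\tilde\kappa(s)-\tilde\kappa(r)\big)dm+\int\Big(\phi^2(r)-\frac rs\Big)h(s)\,dm,
\]
where $I(\Lambda)=\int\big(\tilde\kappa(r)-\frac rs\tilde\kappa(s)\big)dm$. The middle term is $O(\eps^{1/2}Q)$ by Taylor's formula, whose linear term is an integral against $k_1$. The last term equals
\[
\Tr h_1\Xi\,\phi^2(S)S^{-1}+\int\frac rs\big(\phi^2(r)-1\big)h(s)\,dm=O(\eps^{1/2}Q).
\]

\emph{Step 5: averaging over $\Lambda$.} Proposition~\ref{count} now gives
\[
\mathcal N\le\av\kappa\int\vr+I(\Lambda)+C\eps^{1/6}Q+C\eps^{1/45}B+o(1)P+C_{\eps,\vartheta}\int W .
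\]
We integrate against $\omega(\Lambda)e^{-\Lambda}d\Lambda$. Both $Q-B$ and $I(\Lambda)$ have the form treated in Lemma~\ref{cov}; for $I(\Lambda)$, apply Taylor's formula to $\tilde\kappa(r)/r$. So we may replace $e^{-\Lambda}m^\Lambda$ by $m^0$ at the price $o(1)P$.

Since $\eps\int\ell(s)^{-1}\ell(r)^{-2}d\Lambda\lesssim(\eps+|s-r|)^{-1}$, Lemma~\ref{toep} bounds the average of $Q$ by $C\eps^{-1/12}B$. For small $\eps$, Lemma~\ref{gain} bounds the average of $I$ by $-cB$. Fix $\eps$ to be a small absolute constant. Then, for an absolute $0<c_2\le\frac12$,
\[
\mathcal N\le\av\kappa\int\vr-c_2P(\vr)+o(1)P+C_\vartheta\int W .
\]
It remains to use $P(\vr)\ge P-\|\vr-\chi\|_{L^1}$ and $\int\vr\le|\Omega|+2v-\|\vr-\chi\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dilute}]
Given $A$, we choose $\eps$ small, then $h$ small, then $G\ge h^{-2}$ large. The symbol $o(1)$ refers to $\vartheta,\tau,1/d\to0$ after these choices. Put
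\[
\beta=1(E\ge\eps),\qquad g=1(E\ge-G),\qquad u_G=(1-g)u,\qquad\eta=\tfrac14\min(1,E_-)^{2/3},
\]
and
\[
C_0=(\kappa-\bc\kappa\bc)\kappa^{-1/2}=\chi\kappa^{1/2}+\bc[\kappa,\chi]\kappa^{-1/2},\qquad X=Agw\beta\kappa^{-1/2},\qquad C=C_0-X .
\]

\emph{Step 1: the main term.} Let $\psi(q)=e^{-\tau|q|^2}+\min(1,|q_y|^{-2})$. Since $\int we^{\tau\Delta}w\le\vartheta v$, \eqref{dir} gives
\[
\int|\hat w|^2\psi\lesssim(\vartheta+\tau+1/d)P=o(1)P .
\]
By \eqref{kick} and Markov's inequality, $\av{(1+E)1(E>0)\,g(\cdot+q_y)}\lesssim_G\psi$. Hence $\|X\|_2^2+\|gw\kappa\Upsilon^{1/2}\|_2^2=o(1)P$. In the same way,
\[
\big|\av{\beta g(\cdot+q_y)}-\av\beta e^{-\tau|q|^2}\big|^2\lesssim_G\min(1,|q|^2)\,\psi(q).
\]
By Cauchy--Schwarz, $\Tr\beta\chi gw=\av\beta\int w(1-\theta)+o(1)P$. Together with \eqref{c2}, this yields
\begin{equation}\label{mainI}
\|(1-2\eta)^{-1/2}C\|_2^2\le\av\kappa|\Omega|-Av+O(P),
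\end{equation}
with an absolute constant in $O(P)$.

\emph{Step 2: the variables.} Let $k(t)=(1-t/h)1_{[0,h]}(t)$, $e_1=k*(X^*u')$ and $a=\kappa^{1/2}u-e_1$. Since $\bc u'=0$, we have $C_0^*u'=\kappa^{1/2}u'$ and $X^*u'=-A\kappa^{-1/2}\beta wu_G'$. Thus
\[
a'=C^*u'-\frac Ah\kappa^{-1/2}\beta\int_{t-h}^twu_G' .
\]
We take $z=(1-2\eta)^{1/2}u'$, which leads to the operator in \eqref{mainI}. The positive terms $2|\eta^{1/2}u'|^2+\av{u,E_-u}$ of $\q$ remain. Half of them is assigned to the component $\Pi_-u$ of $e$. We call the other half the reserve.

Let $\gamma_t$ be a cutoff at scale $h$ equal to $1$ on $[t-h,t]$, and put
\[
z_1(t)=ch^{-1/2}(-\partial^2+E_-)^{1/2}(\gamma_tu_G)\in L^2(\R^d).
\]
For small absolute $c$, $\int|z_1|^2$ is a small part of the reserve. The last term of $a'$ is $C_1^*z_1$. With $E'=E(p+q_y)$ and $\varpi$ the Fej\'er probability measure of width $1/h$,
\[
\|C_1\|_2^2\lesssim A^2\iint|\hat w(q)|^2\Big\langle\frac\beta\kappa\,1(E'<-G)\frac{(q_t+\xi)^2}{(q_t+\xi)^2+|E'|}\Big\rangle d\varpi(\xi)\,dq\lesssim A^2\Big(\frac1{h\sqrt G}+\frac1d\Big)P .
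\]
To see the last bound, estimate the fraction by $2\min(1,\xi^2/G)+2\min(1,q_t^2/|E'|)$. By \eqref{kick}, $|E'|\ge|q_y|^2/2$ outside a set of weight $O(|q_y|^{-2})$. So the second term has mean $\lesssim q_t^2/|q|^2$, and \eqref{dir} applies. Thus $\|C_1\|_2^2\le P$.

Let $\eta_1=c\sqrt\eps/A^2$. Then $\eta_1\int(|e_1'|^2+h^{-2}|e_1|^2)$ is also a small part of the reserve, so we may include $e_1$ in $e$. Take $h\le\eta_1$. Since $u=\kappa^{-1/2}(a+e_1)+\Pi_-u$, any term $|Lu|^2$ is absorbed at cost $\lesssim\|L\Upsilon^{1/2}\|_2^2$.

\emph{Step 3: the potential.} From $\bc u=0$ we get
\[
Ca-\kappa u=\bc\kappa\bc\,\Pi_-u+Agw(1-\beta)u-Ce_1 .
\]
Since $|\kappa u|^2-|Ca|^2\le2|\av{\kappa u,Ca-\kappa u}|$, three terms must be absorbed.

The first is at most $|[\kappa,\chi]u|^2+|[\kappa,\chi]\Pi_-u|^2$, and costs $O(P)$ by \eqref{c2}.

The second is at most
\[
2|w\kappa u|^2+A^2|w1(|E|<\eps)u|^2+\frac{8A^2}\eps|gw\kappa u|^2+\frac\eps8|1(-G\le E\le-\eps)u|^2+A^2|u_G|^2 .
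\]
The first three of these cost $O(v)+O(A^2\eps^{1/6}v)+o(1)P=O(P)$, and the last two fit into the reserve.

After integration in $t$, the third is bounded by a small part of the reserve plus
\[
O(h)\int_0^h\!\!\int|L_ru|^2\,dt\,dr,\qquad L_r(t)=Aw(t-r)\beta\kappa^{-1/2}C(t)^*\kappa .
\]
Put $F=(1+E)_+\gtrsim\kappa\Upsilon^{1/2}$. The identity $\bc\kappa\bc F=\kappa F\bc+[\bc,\kappa F]\bc+\bc\kappa[\bc,F]$ and Lemma~\ref{comm} give $\|L_r\Upsilon^{1/2}\|_2^2\lesssim A^4P/\eps$. The cost is $O(h^2A^4P/\eps)\le P$.

Lastly, $\av{u,Wu}\le2|W^{1/2}gu|^2+2|u_G|^2$. Proposition~\ref{count} and \eqref{mainI} complete the proof.
\end{proof}

\section{Inequalities involving capacity}\label{sec:cap}

From now on $d\ge d_0\ge6$ is fixed and constants may depend on it. We write $\cp$ for Newtonian capacity.

\begin{proposition}\label{lower}
Let $G$ be bounded and open, and let $F\supset\partial G$ be compact. Let $0\le\psi\le1$ be Lipschitz, compactly supported and equal to $1$ near $F$. Then
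\[
N_{G\setminus F}(\mu)\ge L_d\mu^{d/2}\Big(|G|-C\int\big(\psi^2+\mu^{-1}|\nabla\psi|^2\big)\Big).
\]
\end{proposition}

\begin{proof}
We may assume that $\mu=n/2$ and $\psi$ is smooth. Place $j^d$ disjoint translates of the configuration in a cube of side $t_1$ proportional to $j$. By Cauchy--Schwarz,
\[
\q\big((1-\psi^2)u\big)\le\q(u)+\int V|u|^2,\qquad V=4|\nabla\psi|^2+n\psi^2 .
\]
Restrict $u$ to the transversal Dirichlet modes of the cube with $\kappa\ge\kappa_0$. Apply Lemma~\ref{phase} with $a=\kappa^{1/2}u$, $Y=\kappa$ and $Z=\kappa^{-1/2}V\kappa^{-1/2}$. The index of $\q+V$ is at least $\pi^{-1}\int\tr(Y-Z)-O(t_1^n)$. The modes are bounded by $(2/t_1)^{n/2}$ and $\kappa^{-1}$ is integrable, so $\int\tr Z\lesssim\int V$ for large $j$, uniformly in $\kappa_0$.

The cube with the translates of $F$ removed consists of $j^d$ copies of $G\setminus F$ and an open set of measure at most $t_1^d-j^d|G|$. Apply Theorem~\ref{polya} to the latter, divide by $j^d$, and let $j\to\infty$ and then $\kappa_0\to0$.
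\end{proof}

The opposite inequality is more delicate, because eigenfunctions might vanish on the obstacle of their own accord. In one dimension this does happen.

\begin{theorem}\label{upper}
Let $O$ be the interior of a finite union of closed cubes $Q$ of a grid of side $\ell_0$. Let $K$ be closed, $0\le W\le1$ and $\lambda=n/2$. The index of $\q-W$ on $H_0^1(O\setminus K)$ is at most
\[
L_d\lambda^{d/2}|O|-c\sum_Q\cp(K\cap Q)+C|\partial O|+C\int W,
\]
where $c,C>0$ depend only on $d$ and $\ell_0$.
\end{theorem}

The proof rests on a lemma about operators on $L^2(\R^n)$ that are $t_1$-periodic in each variable. For these, $\tr$ denotes the trace per period cell, that is, the mean of the traces over the Bloch fibres. Schatten norms and scalar products in this section refer to it. Put $\mathcal LX=\kappa X+X\kappa$.

\begin{lemma}\label{bounce}
Fix a real $\beta\in C_c^\infty(\{E>0\})$. Let $0\le V\le\nu\le1$ be periodic in $y$, with integral $m$ over $(0,t_1)^d$. Let $U(t)$ be periodic contractions acting on the range of $1(E>0)$, with $U'=i\mathcal LU+R$. Then
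\[
\Big|\int_0^{t_1}\tr(\beta V\beta U)\,dt\Big|\lesssim_\beta\int_0^{t_1}\|R\|_1dt+\nu^{1/4}m+t_1^n .
\]
\end{lemma}

\begin{proof}
Describe Fourier kernels $X(p,p')$ by $p-p'$ and $\xi=p+p'$. Then $\mathcal L$ is multiplication by $\omega=\kappa(p)+\kappa(p')$. On the support of $\beta(p)\beta(p')$ this function is strictly concave in $\xi$, and $|\nabla_\xi\omega|\asymp|\xi|$.

Call a smooth function a $\delta$-symbol if it is supported in $|\xi|\lesssim\delta$, $|p|\lesssim1$, and its derivatives are $O(\delta^{-k})$, where $k$ counts the derivatives in $\xi$. Multiplying a Fourier kernel by a $\delta$-symbol amounts to integrating $e^{ih\cdot p}Xe^{ih'\cdot p}$ against a density bounded by $C_k\delta^n(1+\delta|h+h'|)^{-k}(1+|h-h'|)^{-k}$ for every $k$.

Decompose $\beta(p)\beta(p')$ into real $\delta$-symbols $g$, boundedly many for each dyadic $\delta\lesssim1$, so that $\pm\partial_{\xi_j}\omega\gtrsim\delta$ on the support of $g$ for some $j$ and some sign. Fix one $g$, and let $C_g$ be the corresponding piece of $\beta V\beta$. Define
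\begin{gather*}
V_\delta(y)=\delta^{n-1}\int V(y+h)(1+\delta|h|)^{-n-1}dh,\\
X'=i\mathcal LX+C_g-V_\delta X-XV_\delta,\qquad X(0)=0 .
\end{gather*}
We have $|\av{\varphi,C_g\varphi'}|\lesssim\delta\,|V_\delta^{1/2}\varphi|\,|V_\delta^{1/2}\varphi'|$. Along the damped one-body evolutions, $\int|V_\delta^{1/2}\varphi(t)|^2dt\le\frac12|\varphi|^2$. Duhamel's formula therefore gives $\|X\|\lesssim\delta$ in operator norm.

Put
\[
\mathcal E=\tfrac12\|X(t_1)\|_2^2+\int\big(\|V_\delta^{1/2}X\|_2^2+\|XV_\delta^{1/2}\|_2^2\big)dt,\qquad\mathcal M=\int\Big\|\int gX\,d\xi_j\Big\|^2dt,
\]
where the last norm is the $L^2$ norm in the remaining variables. The energy identity and Cauchy--Schwarz give
\[
\mathcal E=\Re\int\av{C_g,X}\,dt\lesssim(\delta^{n-1}\nu m\,\mathcal M)^{1/2}.
\]

To bound $\mathcal M$ we use a positive commutator of Kato's type \cite{Ka}. Let $\mathcal A$ act in the variable $\xi_j$, with principal value kernel $ig(\xi)g(\xi')/(\omega(\xi)-\omega(\xi'))$. Then $i[\mathcal A,\mathcal L]$ has the kernel $g(\xi)g(\xi')$, so $\mathcal M=\int\av{X,i[\mathcal A,\mathcal L]X}\,dt$.

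The kernel of $\mathcal A$ is that of the Hilbert transform multiplied by $\delta^{-1}$ times a function smooth at scale $\delta$. So $\delta\mathcal A$ is a rapidly convergent integral of translations at scale $1/\delta$, composed with multiplication of the position kernel by $\operatorname{sgn}(y_j-y_j')$. Since $V_\delta(y+h)\le(1+\delta|h|)^{n+1}V_\delta(y)$, the operator $\delta\mathcal A$ is bounded for each of the three norms in $\mathcal E$. Also $\delta\mathcal AC_g$ is $V$ multiplied by a $\delta$-symbol, so $\int\|\mathcal AC_g\|_1dt\lesssim m/\delta$.

Integrating $\frac d{dt}\av{X,\mathcal AX}$ now gives $\mathcal M\lesssim\mathcal E/\delta+m$, and hence $\mathcal E\lesssim\delta^{(n-2)/2}\nu^{1/2}m$. Finally integrate $\frac d{dt}\av{X,U}$ and use $\int V_\delta\lesssim m/\delta$:
\[
\Big|\int\av{C_g,U}\,dt\Big|\lesssim\delta\,t_1^n+\delta\int\|R\|_1dt+(\mathcal Em/\delta)^{1/2}.
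\]
As $n\ge5$, this is summable over $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
We may assume that $K\subset\overline O$ and that $W$ is supported in $O$. Place $j^d$ separated translates of the configuration in a cube of side $t_1$ proportional to $j$. Let $\sigma$ be the sum of the equilibrium measures of the sets $K\cap Q$ and their translates. Their potentials are bounded, so the Schur test and a cutoff give $\int|\varphi|^2d\sigma\lesssim\|\varphi\|_{H^1}^2$.

Let $u$ be smooth, supported in the cube and zero on the translates of $K$. View it in a Bloch fibre in $y$, with Dirichlet conditions in $t$. Let $u_0$ be its projection onto frequencies of $\R^d$ below a large constant. As in \cite{LSS}, the high frequencies pay for a potential acting on the low ones. Indeed $u_0=-(u-u_0)$ on the support of $\sigma$, so for small $\alpha>0$,
\[
\q(u)-\int W|u|^2\ge\q(u_0)-2\int W|u_0|^2+2\alpha\int|u_0|^2d\sigma .
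\]
Let $V$ be $\alpha\sigma$ averaged over balls of radius $r$, and put $m=\int V$ and $\nu=\sup V\lesssim\alpha r^{-d}$. Since $u_0$ is band-limited, local suprema of $|\nabla u_0|^2$ are bounded by averages of $|u_0|^2$ against an integrable kernel. The right side above is therefore at least
\[
\q(u_0)+\int(V-W_1)|u_0|^2,\qquad\text{with}\quad W_1\ge0,\quad\int W_1\lesssim\int W+r^2m .
\]
Split $u_0=u_++u_-$ according to the sign of $E$. The potential term is at least $\int(\frac12V-2W_1)|u_+|^2-\int(V+2W_1)|u_-|^2$. We bound the two resulting indices on average over the fibres.

For $u_-$ we use the Birman--Schwinger principle. The part of the operator for $V$ with $E\le-4\nu$ has norm at most $\frac14$, and the remaining part has trace $\lesssim\nu^{1/2}m$. So the mean index is $\lesssim\nu^{1/2}m+\int W_1$.

For $u_+$ apply Lemma~\ref{phase} with $Y=\kappa$ and $Z=\kappa^{-1/2}(\frac12V-2W_1)\kappa^{-1/2}$. Put $L=V^{1/2}\kappa^{-1/2}$, $m_1=\int\|L\|_2^2\asymp m$ and $\Phi=\int\|L(U-1)\|_2^2$. The mean index is at most
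\[
L_d\lambda^{d/2}t_1^d-\frac\Phi{8\pi}+C\int W_1 .
\]
By \eqref{ric}, $U'=i\mathcal LU+R$ with $\int\|R\|_1\lesssim\Phi+\int W_1$.

Choose a cutoff $\beta_0\in C_c^\infty(\{E>0\})$, depending only on $d$, with $\int\|L(1-\beta_0)\|_2^2\le m_1/100$. If $\Phi\le m_1/100$, the triangle inequality gives $|\int\av{L\beta_0,L\beta_0U}|\ge m_1/2$. Lemma~\ref{bounce} with $\beta=\beta_0\kappa^{-1/2}$ then shows that in either case
\[
m\lesssim\Phi+\int W_1+\nu^{1/4}m+t_1^n .
\]
Choose $r$ small and then $\alpha$ small. The index of $\q-W$ on the perforated cube is then at most $L_d\lambda^{d/2}t_1^d-cm+C\int W+Ct_1^n$.

The perforated cube contains $j^d$ copies of $O\setminus K$ and, disjoint from them, the complement of the copies of $\overline O$. By Proposition~\ref{lower}, this complement contributes at least $L_d\lambda^{d/2}(t_1^d-j^d|O|)-C(j^d|\partial O|+t_1^n)$. Subtract, divide by $j^d$, and let $j\to\infty$.
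\end{proof}

\section{Application to the Dirichlet Laplacian}\label{sec:app}

We now prove Theorem~\ref{main}. Take $\lambda=n/2$ and $K=\R^d\setminus\Omega$. We shall find one set whose volume lies between $N(\lambda)/L_d\lambda^{d/2}$ and $N(\mu)/L_d\mu^{d/2}$, up to a controlled error.

For a closed cube $Q$ of side $\ell$ put $\gamma(Q)=\ell^{2-d}\cp(K\cap Q)\lesssim1$. We need three facts about capacity; see \cite{Ma} for the first two.
\begin{enumerate}
\item[(i)] $\int_Q|\nabla u|^2\ge c\,\gamma(Q)\ell^{-2}\int_Q|u|^2$ for $u\in H_0^1(\Omega)$.
\item[(ii)] The infimum of $\int(\psi^2+\ell^2|\nabla\psi|^2)$, over Lipschitz $0\le\psi\le1$ supported in $2Q$ and equal to $1$ near $K\cap Q$, is $\lesssim\gamma(Q)|Q|$.
\item[(iii)] Divide $Q$ into congruent cubes $Q'$. Outside a family of total volume $\lesssim\gamma(Q)^{d/(d-2)}|Q|$, one has $\sum\cp(K\cap Q')\lesssim\cp(K\cap Q)$.
\end{enumerate}
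For (iii), let $\varphi$ be the capacitary potential of $K\cap Q$. Discard the cubes on which its mean exceeds $\frac12$; their volume is bounded by Sobolev's inequality. On the others, Poincar\'e's inequality and extension give $\cp(K\cap Q')\lesssim\int_{Q'}|\nabla\varphi|^2$.

We also need a localization formula. Let $G$ be closed and $M\ge2\lambda+2$. Suppose that $\int|\nabla(\varphi u)|^2\ge M\int|\varphi u|^2$ for all bounded Lipschitz $\varphi$ vanishing on $G$. Let $\Theta$ solve $\Theta'=(\frac14\sin^2\Theta+\eps)^{1/2}$, $\Theta(0)=0$, until it reaches $\pi/2$, and keep it constant afterwards. This happens at a point $R\lesssim\log(1/\eps)$. For $\zeta=\cos\Theta(\sqrt M\dist(\cdot,G))$ the IMS formula gives
\begin{equation}\label{ims}
\q(u)\ge\q(\zeta u)+\int(1-\zeta^2)|u|^2-\eps M\int_{0<\dist(x,G)<R/\sqrt M}|u|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
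\emph{Step 1: a coarse set.} Fix $\gamma_*>0$ so small that, when $\gamma(Q)\le\gamma_*$, both $K\cap Q$ and the exceptional family in (iii) have volume at most $|Q|/4$. Fix a grid of side $\ell_0$, so small that $M_0=c\gamma_*\ell_0^{-2}\ge2\lambda+2$.

Let $G_0$ be the union of the grid cubes with $\gamma\le\gamma_*$. There are finitely many, and if there are none then $N(\lambda)=0$ by (i). Let $\eps>0$ be small; the constants $c,C$ below do not depend on it. Let $O$ be the interior of the union of the grid cubes within distance $R_0=C\log(1/\eps)$ of $G_0$. The cutoff $\zeta_0$ of \eqref{ims} for $(G_0,M_0,\eps)$ is then supported in $O$. Put
\[
\mathcal D=\sum_{Q\subset\overline O}\gamma(Q),\qquad\text{so that}\quad|O\setminus G_0|+|\partial O|\lesssim\mathcal D .
\]

\emph{Step 2: a fine set.} Choose a dyadic fraction $\ell_1$ of $\ell_0$ with $\ell_1^2\ll\eps$. For dyadic $\ell\le\ell_1$, let $G_\ell$ be the union of the maximal dyadic cubes $Q'\subset\overline O$ with side in $[\ell,\ell_1]$ and $\gamma(Q')\le\eps$. Apply (iii) to the subcubes of side $\ell_1$. It shows that $G_\ell$ fills at least half of each cube of $G_0$, and that
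\begin{equation}\label{loss}
\sum_{Q'\text{ in }G_\ell}\gamma(Q')|Q'|\le\sum_{Q'\text{ of side }\ell_1}\min(\eps,\gamma(Q'))|Q'|\lesssim\eps\mathcal D .
\end{equation}

Let $Z$ be the union of the cubes of side $\ell_1$ in $\overline O$ with $\gamma>\eps$. It contains $O\setminus G_\ell$, and by monotonicity of capacity it is covered by at most $C_\eps\mathcal D$ grid cubes, where $C_\eps\ge1$. Put $\eps_1=\eps/C_\eps$.

Every cube of side $\ell$ in $\overline O$ that is not contained in $G_\ell$ has $\gamma>\eps$. So \eqref{ims} applies to $\zeta_0u$ with $(G_\ell,c\eps\ell^{-2},\eps_1)$. Let $\zeta_1$ be the corresponding cutoff. Then $\zeta=\zeta_0\zeta_1$ vanishes outside
\[
\Omega_1=\{x\in O:\dist(x,G_\ell)<R_1\ell\},
\]
where $R_1$ depends only on $\eps$ and $d$.

A cube of $G_\ell$ of side $\ell'$ contributes at most $CR_1^d\ell(\ell')^{d-1}$ to $|\Omega_1\setminus G_\ell|$, and contributes nothing unless it lies within $R_1\ell_1$ of $Z$. Summing over dyadic $\ell$ gives $\sum_\ell|\Omega_1\setminus G_\ell|\lesssim R_1^{2d}|Z|$. We may therefore fix $\ell$, bounded below in terms of $\eps$ and $d$, such that
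\begin{equation}\label{layer}
|\Omega_1\setminus G_\ell|\le\eps\mathcal D .
\end{equation}

\emph{Step 3: the bound at $\lambda$.} Let $H$ be the Dirichlet Laplacian of $\Omega$, and let $u$ lie in its spectral subspace below $\lambda$. By (i), the two errors from \eqref{ims} are at most $\eps\int_{O\setminus G_0}|\nabla u|^2+\eps_1\int_Z|\nabla u|^2$.

We have $Hu=F(H)u$ for a fixed $F\in C_c^\infty$. Caccioppoli's inequality and finite propagation speed give, for each grid cube with centre $x_Q$,
\[
\int_Q|\nabla u|^2\lesssim\int_{2Q}\big(|u|^2+|Hu|^2\big)\lesssim\int(1+|x-x_Q|)^{-d-1}|u|^2 .
\]
The errors are thus bounded by $\int W|u|^2$, with $W\le C\eps\le1$ and $\int W\lesssim\eps\mathcal D$. Consequently $\q(\zeta u)-\int W|\zeta u|^2\le\q(u)<0$ for $u\ne0$.

Write $\mathcal N=N(\lambda)/L_d\lambda^{d/2}$ and $P=P(1_{\Omega_1})$. Theorem~\ref{polya} for $\Omega_1$ and Theorem~\ref{upper} for $O\setminus K$ give
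\[
\mathcal N\le|\Omega_1|-cP+C\eps\mathcal D,\qquad\mathcal N\le|O|+C|\partial O|-c\mathcal D+C\eps\mathcal D .
\]

We claim that $|O\setminus\Omega_1|+|\partial O|\lesssim R_0^dP$. Indeed, $P\gtrsim\sum|Q\cap\Omega_1|\,|\tilde Q\setminus\Omega_1|$, where the sum runs over equal or adjacent grid cubes. Call $Q$ full if $|Q\cap\Omega_1|\ge|Q|/2$. For a full cube, $|Q\setminus\Omega_1|$ is controlled by its own term. Any other cube in or next to $O$ lies within $O(R_0)$ of a cube of $G_0$, which is full. It therefore lies within $O(R_0)$ of an adjacent pair of which exactly one is full, and each such pair contributes a constant to $P$. This proves the claim.

A convex combination of the two bounds, with weight $cR_0^{-d}$ on the second, now yields
\begin{equation}\label{atl}
\frac{N(\lambda)}{L_d\lambda^{d/2}}\le|\Omega_1|-cR_0^{-d}\mathcal D+C\eps\mathcal D .
\end{equation}

\emph{Step 4: the bound at $\mu$.} Apply Proposition~\ref{lower} to the interior of $G_\ell$, with $F=\partial G_\ell\cup(K\cap G_\ell)$. Take $\psi$ to be the maximum of the functions from (ii) for the cubes of $G_\ell$ and a cutoff of width $\mu^{-1/2}$ around $\partial G_\ell$.

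Since $\partial G_\ell\subset\partial O\cup Z$, its area is at most $C_\eps'\mathcal D$. By \eqref{loss} and \eqref{layer}, once $\mu$ exceeds a constant depending only on $\eps$ and $d$,
\begin{equation}\label{atm}
\frac{N(\mu)}{L_d\mu^{d/2}}\ge|\Omega_1|-C\eps\mathcal D .
\end{equation}
As $R_0\lesssim\log(1/\eps)$, we can fix $\eps=\eps(d)$ so that $cR_0^{-d}\ge2C\eps$. Comparing \eqref{atl} with \eqref{atm} proves the theorem.
\end{proof}

\end{document}
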